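\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\He}{\mathbb H^2}
\newcommand{\rr}{\mathfrak r}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ns}{\nabla^\Sigma}
\newcommand{\dv}{\operatorname{div}^\Sigma}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}

\begin{document}

\title{Boundary Regularity for the Lagrangian Plateau Problem in $\C^2$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that an area minimizing Lagrangian disc spanning a smooth curve of $\C^2$ is Lipschitz on the closed disc and is a smooth immersion, up to the boundary, outside finitely many points. At a singular boundary point, every tangent map is half of a branched plane or half of a Schoen-Wolfson cone. The proof rests on a boundary version of Rivi\`ere's almost monotonicity formula in the Heisenberg group.}

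\medskip
\noindent{\bf Math. Class. 49Q05, 53D12, 53D10, 35B65}

\medskip
\noindent{\bf Key words.} {\it Lagrangian Plateau problem, boundary regularity, monotonicity formula, Heisenberg group, Schoen-Wolfson cones.}

\section{Introduction}

A solution of the classical Plateau problem for a smooth curve is smooth on the closed disc and has finitely many branch points. This theorem of Hildebrandt \cite{Hil} and Nitsche \cite{Nit} relies on the harmonicity of the coordinates. Allard's approach to boundary regularity \cite{All} starts from a more geometric fact. The dilations centered on a straight line preserve that line, so the monotonicity formula survives at the boundary.

We study the same question under the Lagrangian constraint. Write $z=x+iy\in\C^2$ and $\lambda:=x\cdot dy-y\cdot dx$. A $W^{1,2}$ map $G$ from a planar domain into $\C^2$ is {\it Lagrangian} if $G^*d\lambda=0$ almost everywhere. Let $\Gamma\subset\C^2$ be a smooth embedded closed curve with $\int_\Gamma\lambda=0$, and let $D$ be the unit disc. Consider the Lagrangian maps in $W^{1,2}(D,\C^2)$ whose trace is a continuous, weakly monotone parametrization of $\Gamma$. A {\it solution of the Lagrangian Plateau problem} is a weakly conformal map of least area in this class. The problem goes back to Schoen and Wolfson \cite{SW1}, and solutions exist (\cite{SW2}, \cite{Qiu}).

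The interior theory is well developed. By \cite{SW2}, a solution is a smooth immersion outside a discrete subset of the open disc. Its singularities are modelled on the maps
\begin{equation}\label{cone}
C_{p,q}(re^{i\tau}):=\frac{r^{\sqrt{pq}}}{\sqrt{p+q}}\left(\sqrt q\,e^{ip\tau},\ i\sqrt p\,e^{-iq\tau}\right),\qquad p,q\in\{1,2,\dots\}.
\end{equation}
These are branched planes for $p=q$ and {\it Schoen-Wolfson cones} for $p\ne q$. The map $C_{1,1}$ is a linear isometry. The interior theorem was extended to higher codimension by Qiu \cite{Qiu} and to critical points by Pigati and Rivi\`ere \cite{PR}. Orriols \cite{Orr} proved interior partial regularity for Legendrian currents. Recently Gaia, Li and Orriols \cite{GLO} showed that all the cones with $|p-q|=1$ minimize among discs.

At the boundary, the general theory of Lytchak and Wenger \cite{LW1} gives H\"older continuity. To our knowledge nothing stronger was known, not even the existence of one regular boundary point. Nor was it known whether the interior singularities are finite in number. For Hamiltonian stationary discs in general, Gaia \cite{Gai} has shown that they can accumulate at the boundary. The classical arguments do not apply, because the coordinates are not harmonic and the underlying equation is of fourth order.

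Our main result answers both questions.

\begin{Th}\label{th-main}{\bf [Boundary Regularity]}
Let $G$ be a solution of the Lagrangian Plateau problem for a smooth embedded closed curve $\Gamma\subset\C^2$. There is a finite set $S\subset\overline D$ such that $G$ is a $C^\infty$ immersion on $\overline D\setminus S$. Moreover $G$ is Lipschitz on $\overline D$, and it is of class $C^{1,\mu}$ in a neighbourhood of $\partial D$ for every $\mu<\sqrt3-1$.\hfill$\Box$
\end{Th}

We also describe the boundary singularities. Identify a neighbourhood of a boundary point conformally with a neighbourhood of $0$ in the closed upper half plane $\overline{\C_+}$. A {\it tangent map} is a limit of $(G(r\,\cdot)-G(0))/|G(r)-G(0)|$ along a sequence $r\to0$.

\begin{Th}\label{th-tan}{\bf [Boundary Tangent Maps]}
At every boundary point, every sequence $r\to0$ has a subsequence along which these maps converge, smoothly on compact subsets of $\overline{\C_+}\setminus\{0\}$. Up to a unitary map, the limit is the restriction to $\overline{\C_+}$ of some $C_{p,q}$ with
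\[
p,\ q\ \mbox{ odd}\qquad\mbox{and}\qquad |p-q|\le2 .
\]
The product $pq$ depends only on the point. It equals $1$ exactly when $G$ is a smooth immersion near that point.\hfill$\Box$
\end{Th}

The set $S$ can meet $\partial D$, as an example in the manner of Gulliver \cite{Gul} shows. Restrict $\zeta\mapsto(\zeta^3,\exp(-\sqrt{i/\zeta}))$ to a smooth Jordan domain of $\C_+$ containing the unit half disc. The boundary curve is smooth and embedded, and $0$ is a branch point. A holomorphic curve minimizes area, and it is Lagrangian after a rotation of $\R^4$. We do not decide here whether the case $|p-q|=2$ occurs, nor whether tangent maps are unique.

The idea of the proof comes from Rivi\`ere \cite{Riv}. He works with the lift of the surface to the Heisenberg group, given by a primitive $\varphi$ of $\lambda$, and considers the {\it phase} $\sigma=2\varphi/|z|^2$. An explicit conservation law then controls both the area density and the Dirichlet energy of $\arctan\sigma$. (A less explicit formula appears in \cite{SW2}, and a varifold version in \cite{PR}.) Our starting point is that $\arctan\sigma$ vanishes on each horizontal line through the origin, and that the deformation it generates slides that line along itself. The conservation law therefore holds at the boundary, up to a curvature error. We use it to classify the blow-up limits and to propagate flatness to all smaller scales. Flatness is then improved by comparison with the clamped plate equation.

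\section{Preliminaries}

Let $\He=\C^2\times\R$, with product $(z,\varphi)(z',\varphi')=(z+z',\varphi+\varphi'+\langle iz,z'\rangle)$ and contact form $\alpha=\lambda-d\varphi$. Here $\langle\cdot,\cdot\rangle$ is the real scalar product. A map is {\it horizontal} if it pulls $\alpha$ back to zero. This property is preserved by left translations, by unitary maps and by the dilations $(z,\varphi)\mapsto(cz,c^2\varphi)$. Set
\[
\rho:=|z|,\qquad w:=\tfrac12\rho^2+i\varphi,\qquad \rr:=(\rho^4+4\varphi^2)^{1/4},\qquad t+i\vt:=\log w .
\]
The function $\vt=\arctan\sigma\in[-\pi/2,\pi/2]$ is smooth on $\He\setminus\{0\}$. The gauge $\rr$ defines the distance $d(Q,Q')=\rr(Q^{-1}Q')$. Measuring lengths in $\C^2$, the shortest horizontal curve between two points has length between $d$ and $Cd$.

For a function $F$ on $\He$ put $\nabla^HF:=\nabla_zF+F_\varphi\,iz$ and
\[
X_F:=i\nabla^HF,\qquad W_F:=\big(X_F,\ \langle iz,X_F\rangle-2F\big).
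\]
Then $W_F$ is the unique field with $\alpha(W_F)=2F$ whose flow preserves $\ker\alpha$ (\cite[\S3]{SW2}). We also use the coordinate $u:=\frac12(x\cdot y-\varphi)$, for which $\alpha=2(du-y\cdot dx)$ and $X_u=iy$.

We rely on the following two results.

\medskip
\noindent{\bf (A)} (Gromov, Allcock \cite{Alc}; see \cite[Proposition 2.7]{SW2}.) {\it A closed $W^{1,2}$ curve of length $L$ in $\C^2$ on which $\lambda$ has integral zero is the trace of a Lagrangian map of area at most $CL^2$.} The domain may be any bi-Lipschitz image of $D$.

\medskip
\noindent{\bf (B)} (Schoen and Wolfson \cite{SW2}; see also \cite{PR}.) {\it Consider a nonconstant weakly conformal Lagrangian map on a connected open set. Assume that on every compact disc it minimizes area among Lagrangian maps with the same trace. Then it is locally Lipschitz. Outside a discrete set it is a smooth immersion whose Lagrangian angle $\beta$ is harmonic. At each point of this set, a sequence of rescalings converges in $W^{1,2}_{loc}$ to some $C_{p,q}$ with $pq\ge2$, up to a unitary map.}

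\medskip
From now on $G$ is a fixed solution, and constants may depend on $G$ and $\Gamma$. Let $d\nu:=\frac12|\nabla G|^2\,d\zeta_1d\zeta_2$ be the area measure. The operators $\ns$ and $\dv$ are taken along the tangent plane, which exists $\nu$-almost everywhere. Near a boundary point we use the coordinate $\zeta\in\overline{\C_+}$ and write $D_r^+(a):=\{\zeta\in\overline{\C_+}:|\zeta-a|<r\}$. We stay in a neighbourhood so small that the arcs of $\Gamma$ involved are at most twice as long as their chords.

\medskip
\noindent{\bf Continuity and the lift.} For $a\in\R$ let $L(a,r)$ be the length of the image of the half circle $|\zeta-a|=r$. For almost every $r$, this image and the arc $G([a-r,a+r])$ form a closed curve. By Stokes' theorem $\lambda$ has integral zero on it. Parametrizing the arc at constant speed and using (A), we get
\begin{equation}\label{iso}
\nu(D_r^+(a))\le C\,L(a,r)^2\le C\,r\,\frac{d}{dr}\nu(D_r^+(a)).
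\end{equation}
The same holds for interior discs. By Morrey's lemma $G$ is H\"older continuous on $\overline D$.

The closed form $G^*\lambda$ has a primitive $\varphi\in W^{1,2}$, and $\La:=(G,\varphi)$ is horizontal. For every $Q$ we have $|\nabla d(Q,\La)|\le|\nabla G|$. Morrey's lemma applied to these functions gives, for some $\mu_0>0$,
\begin{equation}\label{holder}
d(\La(\zeta),\La(\zeta'))^2\le C\left(\frac{|\zeta-\zeta'|}{r}\right)^{2\mu_0}\nu(D^+_{2r}(a))\qquad\mbox{on }D_r^+(a),
\end{equation}
and likewise on interior discs. Since the above integrals of $\lambda$ vanish, $\La|_{\partial D}$ parametrizes a horizontal lift $\hat\Gamma$ of $\Gamma$.

\medskip
\noindent{\bf Stationarity.} Let $O\subset\overline D$ be relatively open, with relative boundary $\partial'O$. Let $F$ be smooth and vanish near $\La(\partial'O)$, and let $W_F$ be tangent to $\hat\Gamma$ near $\La(\overline O\cap\partial D)$. Moving $\La|_O$ by the flow of $W_F$ produces competitors. Their energy is at least their area, hence at least the energy of $G$. Therefore
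\begin{equation}\label{stat}
\int_O\dv X_F\,d\nu=\int_O\nabla G\cdot\nabla(X_F\circ\La)=0 .
\end{equation}
As in \cite{PR}, the freedom to choose $O$ allows us to treat different sheets separately.

\medskip
\noindent{\bf Straightening the curve.} Move a point of $\hat\Gamma$ to $0$, rotate its tangent to $e_1=(1,0)$, and dilate by $1/\ell$ with $\ell$ small. In a fixed bounded region the curve then reads $x_2=\xi(x_1)$, $y=Y(x_1)$, $u=u_0(x_1)$, where $\xi,Y,u_0$ are $O(\ell)$ in every $C^m$ norm. Horizontality means $u_0'=Y_1+Y_2\xi'$. Hence $\psi(x):=u_0(x_1)+Y_2(x_1)(x_2-\xi(x_1))$ satisfies
\begin{equation}\label{psi}
u=\psi(x)\ \mbox{ and }\ y=D\psi(x)\ \mbox{ on the curve},\qquad\|\psi\|_{C^m}\le C_m\ell .
\end{equation}
With $\tilde y:=y-D\psi$, define
\begin{equation}\label{Psi}
\Psi(x_1,x_2,y_1,y_2,u):=(x_1,\ x_2-\xi,\ \tilde y_1+\xi'\tilde y_2,\ \tilde y_2,\ u-\psi).
\end{equation}
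This map preserves $\alpha$, sends the curve to the axis $\R e_1\times\{0\}$, and is $O(\ell)$-close to the identity in every $C^m$ norm.

\section{Almost Monotonicity at Boundary Points.}

In this section we extend the conservation law of \cite{Riv} to poles on $\hat\Gamma$. Fix $a\in\overline D$ and translate so that $\La(a)=0$. The functions $\rr,w,t,\vt$ always refer to the chosen pole. We call $(O,R)$ {\it admissible at $a$} if $a\in O$, if $\rr\ge4R$ on $\partial'O$, and if
\[
\mbox{either }\ \overline O\subset D,\qquad\mbox{or }\ a\in\partial D\mbox{ and }R\le R_0 .
\]
Here $R_0>0$ is a small constant depending only on $\Gamma$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[\log4,\infty)$, with $\chi'<0$ in between. Put $\chi_r:=\chi(t-\log(r^2/2))$. It passes from $1$ to $0$ on $\{r\le\rr\le2r\}$. With primes denoting derivatives in $t$, define
\begin{align*}
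\N_O(a,r)&:=\int_O-\chi_r'\,\frac{\cos\vt+\vt\sin\vt}{|w|}\,d\nu,\\
\M_O(a,r)&:=\N_O(a,r)+\int_O\Big[\chi_r'\,|\ns\vt|^2+\big(\tfrac12\chi_r''-\chi_r'\big)\,\vt\,\ns t\cdot\ns\vt\Big]d\nu .
\end{align*}
Both quantities are scale invariant. The integrand of $\N$ is nonnegative, since $\cos\vt+\vt\sin\vt\ge1$. On a cone contained in $\{\varphi=0\}$ both equal the length of the link.

\begin{Lm}\label{lm-mono}
Let $(O,R)$ be admissible at $a$ and set $A(r):=r^{-2}\nu(O\cap\{\rr<r\})$. Then
\begin{equation}\label{dens}
\sup_{r\le R}A(r)+\int_{O\cap\{\rr<R\}}|\ns\vt|^2d\nu\le C\,A(3R).
\end{equation}
As $r\to0$, $\M_O(a,r)$ and $\N_O(a,r)$ have a common limit $\Theta_O(a)$, and
\begin{equation}\label{mono}
\Big|\M_O(a,R)-\Theta_O(a)-\int_O\chi_R\,|\ns\vt|^2d\nu\Big|\le C_1R .
\end{equation}
The constant $C_1$ does not depend on $a$, $O$ or $R$. If $\overline O\subset D$, the left side of (\ref{mono}) is zero.\hfill$\Box$
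\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-mono}.}
We have $\nabla^Ht=z/\bar w=-X_\vt$ and $\nabla^H\vt=iz/\bar w=X_t$. Since the tangent plane is Lagrangian,
\begin{equation}\label{pyth}
|\ns t|^2+|\ns\vt|^2=\frac{\rho^2}{|w|^2}=\frac{2\cos\vt}{|w|}.
\end{equation}
For a complex function $g$ one has $\dv(gz)=\operatorname{Re}(2\bar g+\ns\bar g\cdot\ns w)$. As in \cite[\S3]{SW2}, this gives
\[
\dv X_\vt=-2|\ns\vt|^2,\qquad \dv X_t=-\frac{2\sin\vt}{|w|}-2\,\ns t\cdot\ns\vt .
\]
For $F=f(t)\,\vt$ we obtain the pointwise form of Rivi\`ere's law:
\begin{equation}\label{law}
-\tfrac12\dv X_F=(f-f')|\ns\vt|^2+f'\,\frac{\cos\vt+\vt\sin\vt}{|w|}+\big(f'-\tfrac12f''\big)\vt\,\ns t\cdot\ns\vt .
\end{equation}

We claim that if $f$ is supported in $\{s/2\le\rr\le2s\}$ with $s\le R$, then
\begin{equation}\label{err}
\Big|\int_O\dv X_F\,d\nu\Big|\le C\,\|f\|_{C^3}\ s\,A(3s).
\end{equation}
If $\overline O\subset D$ the integral vanishes by (\ref{stat}). Otherwise dilate by $1/s$ and take $\Psi$ from (\ref{Psi}). On the axis, $F=0$ and $X_F=-2fz/\rho^2$. So $W_F$ is tangent to the axis, and $W_{F\circ\Psi}=\Psi^*W_F$ is tangent to the curve. Thus (\ref{stat}) applies to $F\circ\Psi$. The difference $F\circ\Psi-F$ is supported in $\{\rr<3\}$ and has $C^2$ norm at most $Cs\|f\|_{C^3}$. This proves (\ref{err}).

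For $r\le R$ take $f=\chi_Rh$ with $h:=|w|/(|w|+r^2)$. Then
\[
h-h'=h^2,\qquad 0\le h'-\tfrac12h''=(\tfrac12+h)h'\le\tfrac32h' .
\]
By (\ref{pyth}), $|\ns t\cdot\ns\vt|\le\cos\vt/|w|$. Also $|\vt|\cos\vt\le3/5$. On $\{\rr<R\}$ the right side of (\ref{law}) is therefore at least
\[
h^2|\ns\vt|^2+\frac1{10}\,\frac{r^2}{(|w|+r^2)^2}.
\]
On $\{R\le\rr\le2R\}$ it is $O(R^{-2})$.

Split $f$ by a partition of unity into pieces at the scales $s_j=2^{-j}R$. Their $C^3$ norms are at most $C\min(1,s_j^2/r^2)$. The divergences associated with the partial sums are $O(r^{-2})$, and $\nu(\rr=0)=0$. So we may sum (\ref{err}), which gives
\[
A(r)+\int_{O\cap\{\rr<R\}}h^2|\ns\vt|^2d\nu\le C\,A(3R)+C\,R\sup_{r\le s\le3R}A(s).
\]
The last term is absent in the interior case. In the boundary case the supremum is finite, and it is absorbed if $R_0$ is small. Letting $r\to0$ gives (\ref{dens}).

The pair $(\overline D,R_0)$ is admissible at every boundary point. Hence
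\begin{equation}\label{upper}
\nu\big(d(Q,\La)<r\big)\le C_0\,r^2\qquad\mbox{for all }Q\in\hat\Gamma,\ r>0 .
\end{equation}
Now take $f=\chi_R-\chi_r$. Summing (\ref{err}) with the help of (\ref{upper}) gives
\[
\Big|\M_O(a,R)-\M_O(a,r)-\int_O(\chi_R-\chi_r)|\ns\vt|^2d\nu\Big|\le C_1R ,
\]
with no error in the interior case. This holds with any smaller radius in place of $R$. Hence $\M_O(a,r)$ converges, and (\ref{mono}) follows. Finally (\ref{pyth}) and the Cauchy-Schwarz inequality give
\begin{equation}\label{MN}
|\M_O(a,r)-\N_O(a,r)|^2\le C\,A(2r)\int_{O\cap\{r<\rr<2r\}}|\ns\vt|^2d\nu ,
\end{equation}
and the right side tends to zero.\hfill$\Box$

\medskip
We define the {\it density} $\Theta(a):=\inf_O\Theta_O(a)$, where $O$ runs over the sets that are admissible at $a$ for some $R$. Since $\N$ has a nonnegative integrand, (B) gives
\begin{equation}\label{intdens}
\Theta\ge2\pi\ \mbox{ in }D,\qquad\Theta\ge2\pi\sqrt2\ \mbox{ at the interior singular points.}
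\end{equation}

\section{Compactness and Classification of the Blow-up Limits.}

We now study an arbitrary boundary point, placed at $0\in\overline{\C_+}$. For real $a$ near $0$, let $\ell(a,r)$ be the length of the arc $G([a,a+r])$. We first show that the parametrization does not degenerate at small scales. The proof is a capacity argument of the kind used in quasisymmetric uniformization, see for instance \cite{LW2}.

\begin{Lm}\label{lm-growth}
There are $r_0,C,N>0$ such that, for $|a|\le r_0$, $R\ge1$ and $0<r\le r_0/R$,
\[
\ell(a,r)>0,\qquad C^{-1}\le\frac{\ell(a-r,r)}{\ell(a,r)}\le C,\qquad\nu(D^+_{Rr}(a))\le C\,R^{2N}\ell(a,r)^2 .
\]
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-growth}.}
Take $\La(a)$ as the pole. For $m>0$ and $K\ge4$, truncate $\log(\rr/m)/\log K$ between $0$ and $1$. By (\ref{upper}) and $|\ns\rr|\le1$, this function has Dirichlet energy at most $C/\log K$.

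Given a real center, call a radius $s$ {\it bad} if the half circle of radius $s$ meets both $\{\rr\le m\}$ and $\{\rr\ge Km\}$. On such a half circle the function oscillates by $1$. So the bad radii have measure at most $C/\log K$ for $ds/s$. Fix $K$ so that this is less than $\frac12\log2$.

Choose the center $a+r/2$, any $m>\ell(a-r,r)$, and a radius in $[r/2,r]$ that is not bad. The left endpoint of the half circle lies in $[a-r,a]$, where $\rr\le m$. So $\rr<Km$ at the right endpoint, which lies beyond $a+r$. Hence $\ell(a,r)\le2K\ell(a-r,r)$. The reverse inequality is symmetric. These inequalities hold near every point of $\partial D$. Applied at an endpoint of a maximal arc on which $G$ is constant, they show that no such arc exists.

Next choose the center $a$ and $m=\ell(a-2r,4r)$. If $s\in[r,2r]$ is not bad, its half circle lies in $\{\rr<Km\}$. By (\ref{upper}), the integral of $L(a,s)^2\,ds/s$ over these radii is at most $Cm^2$. So (\ref{iso}) gives $\nu(D_r^+(a))\le Cm^2$. We conclude by iterating $\ell(a,2r)\le C\ell(a,r)$.\hfill$\Box$

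\medskip
Let $\La_{a,r}=(G_{a,r},\varphi_{a,r})$ be obtained from $\zeta\mapsto\La(a+r\zeta)$ by translating $\La(a)$ to $0$, dilating by $1/\ell(a,r)$, and rotating the oriented tangent of $\Gamma$ to $e_1$. A {\it blow-up sequence} is a sequence $\La_k=\La_{a_k,r_k}$ with $a_k\to0$ and $r_k\to0$. We write $\ell_k:=\ell(a_k,r_k)$.

\begin{Lm}\label{lm-comp}
Every blow-up sequence has a subsequence converging to a horizontal map $\La_\infty=(G_\infty,\varphi_\infty)$, uniformly and strongly in $W^{1,2}$ on each $D_R^+$. The map $G_\infty$ satisfies the hypotheses of (B) in $\C_+$. Moreover
\[
G_\infty(0)=0,\quad G_\infty(1)=e_1,\quad G_\infty(\pm(0,\infty))\subset\pm(0,\infty)e_1,\quad|G_\infty|\le C(1+|\zeta|)^N .
\]
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-comp}.}
Lemma~\ref{lm-growth} and (\ref{holder}) give uniform and weak convergence to a horizontal map with the displayed properties.

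In the interior we use a filling argument, as in \cite{SW2}. Every compact disc of $\C_+$ lies in a compact disc $B$ such that a subsequence of $G_k$ is bounded in $W^{1,2}(\partial B)$. Let $\ep_k:=\sup_{\partial B}d(\La_k,\La_\infty)$. Cut $\partial B$ into $n$ arcs on which both curves have length at most $C/n$. Join corresponding endpoints by horizontal curves of length at most $C\ep_k$, and fill the $n$ quadrilaterals using (A). This gives a Lagrangian annulus between the two traces, of area at most $Cn(1/n+\ep_k)^2$. For every Lagrangian map $G'$ on $B$ with the trace of $G_\infty$, minimality thus yields
\[
\limsup_k\frac12\int_B|\nabla G_k|^2\le\operatorname{Area}(G').
\]
The choice $G'=G_\infty$ gives strong convergence on $B$ and conformality of the limit. General $G'$ then gives minimality.

It remains to exclude concentration of energy on $\R$. Given $\ep>0$, there is $\delta>0$ such that every $\La_k$ maps $D_R^+\cap\{\zeta_2<\delta\}$ into the $\ep$-neighbourhood of a boundary arc of bounded length. This neighbourhood is covered by $C/\ep$ balls of radius $2\ep$ centered on the arc. By (\ref{upper}) the strip has energy at most $C\ep$.\hfill$\Box$

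\medskip
Convergence of blow-up sequences is understood in this sense. The quantities $\M$ and $\N$ are integrals of quadratic forms in $\nabla G$ whose coefficients depend continuously on $\La$ and on the pole. So they pass to the limit on bounded domains.

\begin{Lm}\label{lm-cone}
Let $\La_k\to\La_\infty$ be a blow-up sequence with $\Theta(a_k)\to\Theta_\infty$. Assume that for every $\ep>0$ there are pairs $(O_k,R_k)$, admissible at $a_k$ for large $k$, such that
\begin{equation}\label{pinch}
R_k\le\ep,\qquad\ell_k/R_k\to0,\qquad\M_{O_k}(a_k,R_k)\le\Theta_\infty+\ep .
\end{equation}
Then $\varphi_\infty=0$ and, up to a unitary map, $G_\infty=C_{p,q}$ on $\overline{\C_+}$. The integers $p,q$ are odd, and $\Theta_\infty=\pi\sqrt{pq}$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-cone}.}
{\it Step 1: the phase vanishes.} Since $\ell_k/R_k\to0$, a fixed half disc does not meet the rescaled set $\partial'O_k$ for large $k$. So it lies in the rescaled set $O_k$. By (\ref{mono}),
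\begin{equation}\label{small}
\limsup_k\int_{O_k}\chi_{R_k}|\ns\vt|^2d\nu\le C\ep .
\end{equation}
Hence $\vt\circ\La_\infty$ is locally constant on $\{\La_\infty\ne0\}$. By (B) the zeros are countable, so this set is connected. Since $\vt=0$ on the axis, $\varphi_\infty=0$.

\smallskip
{\it Step 2: the origin is the only zero.} A superscript $\infty$ refers to $\La_\infty$. Fix $s>0$. From (\ref{mono}), (\ref{upper}), (\ref{MN}) and (\ref{small}) we get
\[
\N^\infty_{\C_+}(0,s)\le\liminf_k\N_{O_k}(a_k,s\ell_k)\le\Theta_\infty+C\sqrt\ep
\]
for every small $\ep$.

Now choose $b>0$ such that $G_\infty$ has no zero on $|\zeta|=b$. For all small $s$, the pair $(D^+_{br_k}(a_k),s\ell_k)$ is admissible for large $k$. So (\ref{mono}) gives
\[
\N^\infty_{D_b^+}(0,s)=\M^\infty_{D_b^+}(0,s)\ge\Theta_\infty .
\]
Consequently $\N^\infty_{\C_+}(0,s)=\Theta_\infty$ for small $s$, and the open set $\{|\zeta|>b,\ |G_\infty|<s\}$ has zero area. By (B) this set is empty. Since $b$ can be arbitrarily small, $G_\infty$ vanishes only at $0$.

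\smallskip
{\it Step 3: identification.} The relation $d\varphi_\infty=0$ says that $iG_\infty$ is normal. Thus $G_\infty$ is tangent at the immersed points. There $|\ns\rho|=1$ and $\Delta^\Sigma\rho^2=4$, so $v:=\log|G_\infty|$ is harmonic. Being continuous, $v$ is harmonic in all of $\C_+$. Let $v^*$ be its conjugate.

Near an immersed point $v+iv^*$ is a conformal coordinate, in which $\partial_vG_\infty=G_\infty$. Hence
\begin{equation}\label{rep}
G_\infty=e^v\gamma(v^*),
\end{equation}
where $(\gamma,\gamma')$ is a unitary frame with determinant $e^{i\beta}$. The harmonic function $\beta$ depends only on $v^*$, so $\beta'$ is a constant $c$ and
\[
\gamma''=-\gamma+ic\,\gamma' .
\]
Extend $\gamma$ to $\R$ by this equation. The immersed points form a connected set, so (\ref{rep}) holds on $\C_+$ by analytic continuation.

At a real point $\zeta\ne0$, $\gamma(v^*)$ tends to $\pm e_1$. The curve $\gamma$ has unit speed and bounded curvature. So an interval on which it stays within a small distance $\ep$ of a point has length $O(\ep)$. Hence $v^*$ extends continuously to $\R\setminus\{0\}$, with values in the discrete set $\gamma^{-1}(\pm e_1)$. It is therefore constant on each half axis.

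By Schwarz reflection, the even extension of $v$ is harmonic in $\C\setminus\{0\}$. It tends to $-\infty$ at $0$ and is at most $N\log|\zeta|+C$ near infinity. Since $v(1)=0$, we get $v=\kappa\log|\zeta|$ with $\kappa>0$. We may take $v^*=\kappa\arg\zeta$.

Write $c=m-1/m$ with $m>0$. Solving the equation with a unitary initial frame gives
\[
\gamma(s)=\frac{e^{ims}f_1+m\,e^{-is/m}f_2}{\sqrt{1+m^2}}
\]
for a unitary basis $(f_1,f_2)$. The condition $\gamma(\kappa\pi)=-\gamma(0)$ says that $p:=\kappa m$ and $q:=\kappa/m$ are odd integers. This is (\ref{cone}), and the link has length $\pi\kappa=\pi\sqrt{pq}$.\hfill$\Box$

\medskip
If $a_k=0$, hypothesis (\ref{pinch}) holds with a pair $(O,R)$ independent of $k$, by the definition of $\Theta(0)$. Since the boundary point was arbitrary, we obtain
\begin{equation}\label{gap}
\Theta(a)=\pi\quad\mbox{or}\quad\Theta(a)\ge\pi\sqrt3\qquad\mbox{for every }a\in\partial D .
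\end{equation}

\section{Smooth Convergence near the Immersed Points of a Limit.}

On a smooth horizontal surface through the origin one has $\varphi=O(\rho^3)$, so $\vt=O(\rho)$ and $\ns\vt=O(1)$. For a smooth embedded piece, $\M$ therefore tends to $2\pi$ at an interior pole and to $\pi$ at a boundary pole, as the radius tends to zero.

The interior case is essentially the $\ep$-regularity theorem of \cite{SW2}. We derive the form we need from (B), by a blow-up argument in the manner of White \cite{Whi}.

\begin{Lm}\label{lm-int}
Let $\La_k\to\La_\infty$ be a blow-up sequence, and let $G_\infty$ be a smooth immersion near $\zeta_0\in\C_+$. Then $G_k\to G_\infty$ in $C^\infty$ near $\zeta_0$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-int}.}
Take discs $O''\Subset O'\Subset O\Subset\C_+$ centered at $\zeta_0$ such that $G_\infty$ embeds $\overline O$. Let $b_k\to b$ in $\overline{O'}$. For small $R$, the quantity $\M_O(b_k,R)$ of $\La_k$ tends to $\M^\infty_O(b,R)$. The latter tends to $2\pi$ as $R\to0$. By (\ref{mono}) and (\ref{intdens}), $G_k$ has no singular point in $\overline{O'}$ for large $k$. For the same reason, with the poles $\La_k(b_k)$,
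\begin{equation}\label{diss}
\lim_{R\to0}\limsup_k\int_{O\cap\{\rr<R\}}|\ns\vt|^2d\nu_k=0 .
\end{equation}

Suppose the second fundamental forms $\mathrm{II}_k$ are unbounded on $O''$. The intrinsic distance from $O''$ to $\partial O'$ is bounded below. Maximize $|\mathrm{II}_k|\operatorname{dist}(\cdot,\partial O')$ on $O'$, and dilate so that $|\mathrm{II}_k|=1$ at the maximum point. Near this point the surfaces are gradient graphs of a fixed size with $|\mathrm{II}_k|\le2$. The angle $\beta$ of such a graph is the sum of the arctangents of the eigenvalues of the Hessian, and it is harmonic. Schauder estimates for these two equations give a smooth limit $\Sigma_*$, which is not flat.

By (\ref{diss}), the phase with pole at any $z'\in\Sigma_*$ is constant on $\Sigma_*\setminus\{z'\}$, hence zero. So $z-z'\in T_z\Sigma_*$ for all $z,z'\in\Sigma_*$. Thus $\Sigma_*$ is flat, a contradiction.

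The curvature is therefore bounded. By equicontinuity, $G_k$ maps a fixed disc around $\zeta_0$ into a single graph with uniform $C^\infty$ bounds. In isothermal coordinates of this graph, $G_k$ is a bounded holomorphic function. The lemma follows.\hfill$\Box$

\begin{Lm}\label{lm-bdry}
Let $\La_k=\La_{0,r_k}\to\La_\infty$, and let $G_\infty$ be a smooth immersion up to the boundary near $\zeta_0\in\R$. Then, on a fixed half disc centered at $\zeta_0$, the maps $G_k$ are smooth up to the boundary for large $k$ and converge to $G_\infty$ in $C^\infty$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-bdry}.}
Let $O$ be a half disc centered at $\zeta_0$ whose closure is embedded by $G_\infty$. Let $I\subset O$ be a compact interval centered at $\zeta_0$, and let $I'$ be its middle half. Write
\[
G^k_{b,s}:=G_{r_kb,\,r_ks},\qquad\ell_k(b,s):=\ell(r_kb,r_ks).
\]
In Steps 1 and 2, limits are taken as $k\to\infty$ and $s\to0$, at unrelated speeds and uniformly in $b$.

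\smallskip
{\it Step 1: flatness at all scales.} We claim that for $b\in I$ every limit of $G^k_{b,s}$ is a linear isometry. We may assume that $b$ converges. Given $\ep>0$, fix $R$ so small that the quantity $\M_O(b,R)$ of $\La_k$ is at most $\pi+\ep$ for large $k$. In the original scale this radius is $R\ell_k\to0$. Then (\ref{mono}) and (\ref{gap}) give $\Theta(r_kb)\to\pi$. Also $\ell_k(b,s)/\ell_k\to0$ by equicontinuity. So lemma~\ref{lm-cone} applies with $\Theta_\infty=\pi$, which proves the claim.

By lemma~\ref{lm-int} the convergence is smooth inside $\C_+$. In particular
\[
\ell_k(b,s/2)/\ell_k(b,s)\to\tfrac12,\qquad|\nabla G^k_{b,s}(i)|\to\sqrt2 .
\]
For $b\in I'$ and $\zeta\in D_1^+$, we use these limits at the base point $b+s\zeta_1$ and iterate the first one over dyadic scales. This gives
\[
|\nabla G^k_{b,s}(\zeta)|\le\frac{2\,\ell_k(b+s\zeta_1,s\zeta_2)}{\zeta_2\,\ell_k(b,s)}\le C\,\zeta_2^{-\eta},\qquad\mbox{with }\eta\to0 .
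\]
For $b\in I'$, the convergence to linear isometries therefore holds in $W^{1,n}(D_1^+)$ for every $n<\infty$.

\smallskip
{\it Step 2: decay of the excess.} Define
\[
e_k(b,s)^2:=\min_\Pi\int_{D_1^+}|\nabla(\pi_{\Pi^\perp}G^k_{b,s})|^2,\qquad E_k(b,s):=e_k(b,s)+\ell_k(b,s)^{1/2}.
\]
Here $\Pi$ runs over the Lagrangian planes containing $e_1$, and $\pi_{\Pi^\perp}$ is the normal projection. We claim that there is $\delta\in(0,1/4)$ such that
\begin{equation}\label{decay}
E_k(b,\delta s)\le\delta^{1/4}E_k(b,s)\qquad\mbox{for }b\in I',\ k\mbox{ large and }s\mbox{ small.}
\end{equation}
Take any sequence $(k_j,b_j,s_j)$ with $k_j\to\infty$, $b_j\in I'$ and $s_j\to0$. Denote the corresponding maps by $x^j+iy^j$, their $u$-coordinates by $u^j$, and the values of $E$ and $\ell$ by $E_j$ and $\ell^j$. By Step 1, $E_j\to0$. By definition $\ell^j/E_j\to0$. After a unitary map fixing $e_1$, the optimal plane is $\R^2$, and $x^j\to(\zeta_1,\zeta_2)$ in every $W^{1,n}(D_1^+)$.

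Put $V^j:=y^j/E_j$. Then $\|\nabla V^j\|_{L^2}\le1$, and $V^j\to0$ uniformly on the diameter by (\ref{psi}). A subsequence converges to some $V$, weakly in $W^{1,2}$ and strongly in every $L^n$. Since $du^j=y^j\cdot dx^j$ and $u^j(0)=0$, the functions $u^j/E_j$ converge in every $W^{1,n}$ to a function $U\in W^{2,2}$. It satisfies
\[
\nabla U=V\ \mbox{ in }D_1^+,\qquad U=0\ \mbox{ and }\ \nabla U=0\ \mbox{ on the diameter.}
\]
Apply (\ref{stat}) on $D_1^+$ to $F=f(x)$, with $f$ compactly supported in the open half disc. Here $X_F=iDf(x)$, so $\int\nabla V^j\cdot\nabla(Df(x^j))=0$. In the limit we get
\begin{equation}\label{bih}
\int_{D_1^+}D^2U:D^2f=0\qquad\mbox{for all }f\in W^{2,2}_0 .
\end{equation}
Thus $U$ is biharmonic and clamped along the diameter. The boundary estimates of \cite{ADN} give $\|U\|_{C^3(D^+_{1/2})}\le C$, with $C$ universal. Since $\nabla U$ vanishes on the diameter, $D^2U(0)=c\,e_2\otimes e_2$ for some $c\in\R$.

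We next show that the convergence is strong. Let $\eta\in C_c^\infty(D)$ be nonnegative and equal to $1$ on $\{|x|\le1/2\}$. With $\psi^j$ as in (\ref{psi}), take $F=\eta(x)(u-\psi^j(x))$. Then
\[
X_F=i\big[\eta\,(y-D\psi^j)+(u-\psi^j)D\eta\big],
\]
and $W_F$ vanishes on the boundary curve. Divide (\ref{stat}) by $E_j^2$. Since $\psi^j/E_j\to0$ in $C^2$, we find
\[
\lim_j\int\eta(x^j)|\nabla V^j|^2=-\int\nabla V:\big[V\otimes\nabla\eta+\nabla(U\nabla\eta)\big]=\int\eta\,|\nabla V|^2 .
\]
The last equality is (\ref{bih}) with $f=\eta U$. So $V^j\to V$ strongly in $W^{1,2}(D^+_{1/2})$.

Now let $\Pi_j$ be spanned by $e_1$ and $e^{icE_j}e_2$. The components of the map normal to $\Pi_j$ are
\[
\big(y_1^j,\ \cos(cE_j)\,y^j_2-\sin(cE_j)\,x^j_2\big).
\]
After division by $E_j$, their gradient converges in $L^2(D^+_{1/2})$ to $D^2U-D^2U(0)$. On $D_\delta^+$ this limit has $L^2$ norm at most $C\delta^2$. Moreover $\ell_{k_j}(b_j,\delta s_j)/\ell^j\to\delta$. Hence
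\[
\limsup_j\frac{E_{k_j}(b_j,\delta s_j)}{E_j}\le C\delta+\delta^{1/2}.
\]
For a small universal $\delta$ this is less than $\delta^{1/4}$, which proves (\ref{decay}). By iteration there are $k_0$ and $s_0>0$ such that
\begin{equation}\label{rate}
e_k(b,s)\le C\,s^{1/4}\qquad\mbox{for }k\ge k_0,\ b\in I',\ s\le s_0 .
\end{equation}

\smallskip
{\it Step 3: $C^1$ convergence.} Let $T_k(\zeta)$ be the tangent plane of $G_k$. Increase $k_0$ and decrease $s_0$ if necessary. By Step 1, the maps $G^k_{b,s}$ are then $C^4$-close to linear isometries on $\{|\zeta-i/2|\le1/4\}$. Interpolating with (\ref{rate}), the gradient of their normal component is $O(s^{1/8})$ in $C^1$ there. Scaling back gives
\[
|\nabla T_k(\zeta)|\le C\,\zeta_2^{-7/8}\qquad\mbox{on }I'\times(0,s_0/2).
\]
So $T_k$ is bounded in $C^{1/8}$ up to the boundary. By lemma~\ref{lm-int} it converges to the tangent plane $T_\infty$ of $G_\infty$, and the convergence is uniform.

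Rotate so that $T_\infty(\zeta_0)=\R^2$ with its orientation, keeping $e_1$ fixed. On a small fixed half disc around $\zeta_0$, the map $G_k=x+iy$ satisfies $dy=M_k\,dx$, where the matrices $M_k$ are small and uniformly H\"older. Set $\tilde x_2:=x_2-\xi_k(x_1)$, where $\xi_k$ describes the boundary curve. This function vanishes on $\R$.

In the coframe $(dx_1,d\tilde x_2)$, the induced metric is a multiple of $|dx_1+c_k\,d\tilde x_2|^2$. The complex functions $c_k$ are close to $i$ and uniformly H\"older. Conformality gives
\begin{equation}\label{CR}
\partial_{\bar\zeta}x_1=-c_k\,\partial_{\bar\zeta}\tilde x_2,\qquad\mbox{hence}\qquad\operatorname{Im}\partial_\zeta\big(c_k\,\partial_{\bar\zeta}\tilde x_2\big)=0 .
\end{equation}
The second equation is uniformly elliptic and in divergence form, with zero data on $\R$. By \cite[\S8.11]{GT}, $\tilde x_2$ is bounded in $C^{1,\mu}$ up to the boundary for some $\mu>0$. So are $x_1$ and $y$. Thus $G_k\to G_\infty$ in $C^1$ near $\zeta_0$, and $G_k$ is an embedding there.

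\smallskip
{\it Step 4: higher regularity.} The image of $G_k$ is now the graph of $Du_k$ over one side of the curve $x_2=\xi_k(x_1)$. The functions $u_k$ are bounded in $C^{2,\mu}$ and have small Hessian. By (\ref{psi}), $u_k$ and $Du_k$ have uniformly smooth boundary values. Each $u_k$ is a critical point of $\int\sqrt{\det(I+(D^2u)^2)}$, whose integrand is uniformly convex near $D^2u=0$.

Assume a bound in $C^{m,\mu}$ with $m\ge2$, and flatten the boundary. The tangential difference quotients of $u_k$ solve a linear elliptic Dirichlet problem of fourth order, in double divergence form, with $C^{m-2,\mu}$ coefficients. By the Schauder estimates of \cite[\S\S7, 9]{ADN}, the tangential derivative of $u_k$ is bounded in $C^{m,\mu}$. The boundary values of $\beta$ are thus bounded in $C^{m-1,\mu}$.

Since $\beta$ is harmonic for a $C^{m-2,\mu}$ metric, it is bounded in $C^{m-1,\mu}$ up to the boundary. The elliptic equation $\operatorname{tr}\arctan D^2u_k=\beta$ then controls the remaining normal derivative. So $u_k$ is bounded in $C^{m+1,\mu}$.

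By induction $u_k$ is bounded in every $C^m$. The coefficient $c_k$ in (\ref{CR}) is then a uniformly smooth function of $(x_1,\tilde x_2)$. Bootstrapping in (\ref{CR}) finishes the proof.\hfill$\Box$

\section{Proof of the main theorem~\ref{th-main}.}

Place a boundary point at $0$, and let $\kappa:=\Theta(0)/\pi$. By lemmas~\ref{lm-comp} and~\ref{lm-cone}, every sequence $r_k\to0$ has a subsequence along which $G_{0,r_k}$ converges to a unitary image of some $C_{p,q}$ with $\sqrt{pq}=\kappa$. This limit is a smooth immersion on $\overline{\C_+}\setminus\{0\}$. By lemmas~\ref{lm-int} and~\ref{lm-bdry}, the convergence is smooth on $\overline{\C_+}\cap\{1/2\le|\zeta|\le2\}$. Since the sequence was arbitrary, $G$ is a smooth immersion on $D_r^+(0)\setminus\{0\}$ for some $r>0$.

Finitely many such half discs cover a neighbourhood of $\partial D$. By (B), only finitely many singular points lie in the remaining compact subset of $D$. So the singular set $S$ is finite.

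If $\kappa=1$, the limit is a linear isometry, and lemma~\ref{lm-bdry} also applies at $\zeta_0=0$. Then $G$ is a smooth immersion near $0$.

Otherwise $\kappa\ge\sqrt3$ by (\ref{gap}). All the limits are homogeneous of degree $\kappa$, so $\ell(0,r/2)/\ell(0,r)\to2^{-\kappa}$. Hence $\ell(0,r)\le C_\ep r^{\kappa-\ep}$ for every $\ep>0$. The smooth convergence on half annuli then gives
\begin{equation}\label{order}
|\nabla^mG(\zeta)|\le C_{m,\ep}\,|\zeta|^{\kappa-\ep-m}\qquad\mbox{near }0,\quad m\ge1 .
\end{equation}
The cases $m=1,2$ show that $G\in C^{1,\mu}$ near $0$ for every $\mu<\sqrt3-1$. Together with (B), this shows that $G$ is Lipschitz on $\overline D$. Theorem~\ref{th-main} is proved.\hfill$\Box$

\section{Proof of the tangent map theorem~\ref{th-tan}.}

Since $|G(r)-G(0)|/\ell(0,r)\to1$, the tangent maps are, up to a unitary map, the limits found in the previous section. There $pq=\kappa^2$ depends only on the point. If $pq=1$ the point is regular. If $pq>1$, then $dG(0)=0$ by (\ref{order}). It remains to prove that $|p-q|\le2$.

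We adapt the stability argument of \cite[\S7]{SW2}. By lemma~\ref{lm-comp} a tangent map minimizes area on compact discs of $\C_+$. Let $H$ be its mean curvature. Oh's second variation formula \cite{Oh} gives
\[
\int\Big[(\Delta^\Sigma f)^2-2\langle\mathrm{II}(\ns f,\ns f),H\rangle+\langle i\ns f,H\rangle^2\Big]d\nu\ge0\qquad\mbox{for }f\in C_c^\infty(\C_+).
\]
On $C_{p,q}$ the metric is $d\rho^2+pq\,\rho^2d\tau^2$. Only the angular component of $\mathrm{II}$ can be nonzero, and $|H|=|p-q|/(\sqrt{pq}\,\rho)$. The integrand is therefore
\[
(\Delta^\Sigma f)^2-\frac{(p-q)^2}{p^2q^2\rho^4}\,(\partial_\tau f)^2 .
\]
Take $f=\rho\,g(\tau)\,\eta(\ep\log\rho)$ with a cut-off $\eta$, and let $\ep\to0$. By density we obtain
\[
\int_0^\pi\big[(g''+pq\,g)^2-(p-q)^2g'^2\big]d\tau\ge0\qquad\mbox{for all }g\in W_0^{2,2}(0,\pi).
\]
The number $m:=(p+q)/2$ is an integer, and $g=\cos(m-1)\tau-\cos(m+1)\tau$ belongs to $W^{2,2}_0(0,\pi)$. If $|p-q|\ge4$, both $m-1$ and $m+1$ lie strictly between $p$ and $q$. The integral then equals
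\[
\frac\pi2\sum_{n=m\pm1}(n^2-p^2)(n^2-q^2)<0 ,
\]
a contradiction. Since $p-q$ is even, $|p-q|\le2$. Theorem~\ref{th-tan} is proved.\hfill$\Box$

\end{document}
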